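\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide,parskip,hyperref}
\numberwithin{equation}{section}
\newcounter{para}[section]
\renewcommand{\thepara}{\S\arabic{section}.\arabic{para}}
\newcommand{\pg}[1][]{\par\medskip\refstepcounter{para}\noindent\textbf{\thepara\ #1}\ }
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\heart}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\hA}{\hat{A}}
\newcommand{\hZ}{\hat{Z}}
\newcommand{\tL}{\tilde{\Lambda}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\perf}{perf}
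\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Auteq}{Auteq}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\id}{id}

\title{Autoequivalences of crepant resolutions of \(cA_n\)\\ singularities via arcs on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Evans and Lekili realised the perfect complexes on a crepant partial resolution of \(uv=f_0\cdots f_n\) inside the Fukaya category of a cylinder with \(n+1\) marked points, and obtained a mapping class group action. We show that, modulo the twists about the two ends, this action is faithful exactly when the \(f_i\) have a common zero. If the \(f_i\) are non-zero-divisors in a local or positively graded ring, then mapping classes, shifts and line bundles give all autoequivalences which are linear over the singularity. There are no hypotheses on smoothness, dimension or characteristic. After completing, we classify tilting complexes and spherical objects by arcs, and prove that the entire space of stability conditions is contractible.
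\end{abstract}

\section{Introduction}

\pg Take a cylinder with one marked point, weighted by an element \(f\) of a ring \(S\). In the relative wrapped Fukaya category, an arc from one end to the other has endomorphism ring \(Z=S[u,v]/(uv-f)\), so it generates \(\perf(Z)\). The only \(Z\)-linear symmetries of this category are shifts and line bundles, just as a sphere with three punctures has no pure mapping classes. Adding marked points creates both mapping classes and autoequivalences. The theme of this paper is that, under mild hypotheses, it creates exactly as many of one as of the other, however singular the coefficient ring may be.

\pg\label{pg:EL} We build on the work of Evans and Lekili \cite{EL}. Fix a field \(k\) and \(n\geq1\), and put \(N=n+1\). Let \(D=\{z_0,\ldots,z_n\}\) be equally spaced points on the zero section of \(\Sigma=T^*S^1\), and let \(L_i\) be a cotangent fibre between \(z_{i-1}\) and \(z_i\), for \(i\in\Z/N\). Let \(S\) be a commutative noetherian algebra over \(R=k[t_0,\ldots,t_n]\), and let \(f_i\) be the image of \(t_i\). Define \(A=A(f)\) to be the path algebra over \(S\) of the quiver with arrows \(a_i\colon L_i\to L_{i+1}\) and \(b_i\colon L_{i+1}\to L_i\), modulo
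\[b_ia_i=f_ie_i,\qquad a_ib_i=f_ie_{i+1}.\]
Its centre is \(Z=S[u,v]/(uv-f_0\cdots f_n)\). The main theorem of \cite{EL} says that the \(L_i\) split-generate a copy of \(\perf A\) in the wrapped Fukaya category of \((\Sigma,D)\) with coefficients in \(S\), and that this subcategory is preserved by the group \(\Gamma(T^*S^1,D)\) of compactly supported mapping classes fixing \(D\) pointwise. It leaves open the kernel and the image of this action.

\pg\label{pg:setting} We need some terminology.
\begin{itemize}
\item \(\Mod\) is the group of isotopy classes of orientation-preserving homeomorphisms of \((\Sigma,D)\) fixing each end, the ends being treated as punctures. For \(\gamma\in\Mod\) with \(\gamma(z_i)=z_{\sigma(i)}\), put \((\gamma^*f)_i=f_{\sigma(i)}\). Let \(\Mod_f\) be the subgroup where \(f_{\sigma(i)}S=f_iS\) for all \(i\). The pure subgroup \(\PMod\) is the quotient of \(\Gamma(T^*S^1,D)\) by the Dehn twists about the two ends.
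\item An {\em arc} is an embedded path in \(\Sigma\setminus D\) from one end to the other. A {\em matching path} is an embedded path joining two distinct points of \(D\) and missing the others. Both are taken up to isotopy.
\item \(S\) is {\em centred} if there is a maximal ideal \(\m\) such that the \(f_i\) are non-zero-divisors in \(\m\) and, for every \(I\subset\Z/N\), all associated primes of \(S/(f_i:i\in I)\) lie in \(\m\). The condition on primes is automatic if \(S\) is local, or if \(S\) is positively graded with \(S_0=k\), the \(f_i\) are homogeneous and \(\m=S_{>0}\).
\item In the {\em local setting}, \((S,\m,\kappa)\) is local and the \(f_i\) are arbitrary elements of \(\m\). Then \(\hZ\) and \(\hA\) are the completions at \(\n=(\m,u,v)\), and \(\DD\) is the derived category of complexes of \(\hA\)-modules with total cohomology of finite length. The simple modules are \(\kappa_0,\ldots,\kappa_n\). A {\em brick} is an object \(E\in\DD\) with \(\Hom^{<0}(E,E)=0\) and \(\End(E)=\kappa\).
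\end{itemize}

\pg[Main Theorem.]\label{thm:main} {\em There are \(Z\)-linear equivalences \(\Phi_\gamma\colon\perf A(\gamma^*f)\to\perf A(f)\), for \(\gamma\in\Mod\), with \(\Phi_{\gamma\gamma'}\cong\Phi_\gamma\Phi_{\gamma'}\). They agree with the functors of \cite{EL} up to rescaling \(u\) and \(v\), and have the following properties.}
\begin{enumerate}[A.]
\item {\em The action of \(\PMod\) on \(\perf A\) is faithful if and only if \((f_0,\ldots,f_n)\neq S\).} (See \ref{pf:A}.)
\item {\em If \(S\) is centred, the group of all \(Z\)-linear autoequivalences is
\[\Auteq_Z(\perf A)\cong\Mod_f\times\Pic(Z)\times\Z.\]
If \(S\) is also local, then \(\Auteq_{\hZ}(\perf\hA)\cong\Mod_f\times\Z\).} (See \ref{pf:B1}--\ref{pf:B3}.)
\item {\em In the local setting, the perfect complexes \(T\) over \(\hA\) with \(\Hom^{>0}(T,T)=0\) are exactly the shifts of direct sums of pairwise disjoint arcs. Hence every silting complex is tilting, and the basic ones are the \(\bigoplus_j\Phi_\gamma L_j[m]\).} (See Section \ref{sct:fibre}.)
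\item {\em In the local setting with \(\kappa\) algebraically closed, every brick is \(\Phi_\gamma M[m]\), where \(M\) is a simple module or a module of dimension vector \((1,\ldots,1)\). Up to shift, bricks of the first kind correspond bijectively to matching paths.} (See Section \ref{sct:bricks}.)
\item {\em Under the hypotheses of (D), the space \(\Stab(\DD)\) of all stability conditions with the support property is the product of \(\C\) with the Teichm\"uller space of the \((n+3)\)-punctured sphere. In particular it is connected and contractible.} (See Section \ref{sct:stab}.)
\end{enumerate}

\pg[Remarks.] (i) Linearity over \(Z\) was predicted in \cite{EL}. In \ref{cor:compare} we confirm it up to a character with values in \(k^\times\).

(ii) Part (B) needs some global hypothesis. Suppose that \(n=1\) and that \(f_0,f_1\in k[x,y]\) define smooth curves meeting transversely in two points. The spherical twist in one exceptional curve is trivial near the other, whereas a nontrivial \(\Phi_\gamma\) is nontrivial near both.

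\pg[Mirror symmetry interpretation.] By \cite[Section 4]{EL}, for finitely generated \(S\) we have \(\perf A\simeq\perf\YY_S\), where \(\YY_S\) is the base change of the toric crepant resolution \(\YY\) of \(\YY_0=\{uv=t_0\cdots t_n\}\). The category \(\DD\) corresponds to complexes of coherent sheaves supported on the chain of \(n\) projective lines over \(\n\).

\pg[Example.] For \(S=R\) we have \(\Mod_f=\PMod\), and \(\Pic(Z)=0\) because \(\YY_0\) is affine and toric. So the \(\YY_0\)-linear autoequivalences of the \((n+2)\)-fold \(\YY\) form the group \(\PMod\times\Z\), which is isomorphic to the pure braid group on \(n+2\) strands.

\pg[Example.] For \(S=\C[\![x,y]\!]\), the theorem applies to the partial resolution given by any factorisation of any \(cA\) threefold singularity \(uv=f(x,y)\), isolated or not. When the resolution is smooth, its spherical objects in \(\DD\) correspond, up to shift, to the matching paths from \(z_p\) to \(z_q\) for which the curves \(f_p=0\) and \(f_q=0\) are transverse (\ref{cor:spherical}).

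\pg[Earlier work.] Mamaev \cite{Mamaev} has extended the invariance statement of \cite{EL} to general surfaces and DG coefficients. The method of proving faithfulness through intersection numbers is due to Khovanov and Seidel \cite{KhS}, and was carried out for annular braids in \cite{GTW}. For braid groups of finite type acting on deformations and flops, see \cite{DS,HiW1}. Hirano and Wemyss \cite{HiW2} describe a component of \(\Stab(\DD)\) as a covering space for all Gorenstein terminal flops.

The closest results concern smooth surfaces and threefolds. For the minimal resolution of the \(A_n\) surface singularity, the autoequivalences, spherical objects and stability conditions were determined by Ishii, Ueda and Uehara \cite{IU,IUU}. Toda \cite[Section 7]{Toda} treats the autoequivalences of smooth small resolutions of isolated \(cA_n\) threefolds by comparing stability conditions with the surface case; see also \cite{XL}. We claim no novelty for the statements about autoequivalences and stability conditions in these two situations. Keating and Smith \cite{KS} classified spherical objects for the conifold, and Hara and Wemyss \cite{HaW1} did so inside the null category of any flop; the survey \cite[\S1.9]{HaW2} also describes related work of Shimpi. That silting implies tilting for affine preprojective algebras is attributed to Iyama in \cite{KM}. To our knowledge, the theorem is new for \(\YY\) when \(n\geq2\) and for general singular or non-isolated threefolds, and (D) is new even for smooth threefolds when \(n\geq2\).

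\pg[Method.] Everything is reduced to the central fibre, where the algebra is gentle and objects are curves. This dictionary comes from \cite{HKK,OPS}. It was applied to silting objects in \cite{APS}, and to autoequivalences and spherical objects by Opper \cite{Opper1,Opper2}. We quote the classification of objects and prove the parts of the dictionary that we need. Comparing tilting complexes with their reductions is an idea of Rickard \cite{Rickard} (see also \cite{Eisele}), and pushing stable objects forward from a fibre is an idea of Toda \cite{Toda}.

\section{Half-twists}

\pg[Conventions.] We compose from right to left and use right modules, so \(L_i=e_iA\) and \(\Hom(L_i,L_j)=e_jAe_i\). We write \(\Hom^\bullet\) for the morphism complex and \(\Hom^*=\bigoplus\Hom^m\) for its cohomology.

Give \(a_i\) weight \(1\) and \(b_i\) weight \(-1\). For each vertex and each \(w\in\Z\) there is one path \(p_w\) of weight \(w\) which starts there and uses only \(a\)'s or only \(b\)'s. These paths form an \(S\)-basis of \(A\) \cite[Section 4]{EL}. The elements \(u\) and \(v\) are the sums of the cycles \(p_N\) and \(p_{-N}\), and \(e_iAe_i\cong Z\). Adjacent components of a central element differ by an element killed by \(u\) and \(v\), so they are equal. This shows that the centre is \(Z\).

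\pg[Functors.]\label{pg:extend} All functors are \(k\)-linear \(A_\infty\)-functors, up to isomorphism. We use the following standard fact (cf.\ \cite{Keller}). {\em Let \(\mathcal B\) be a \(k\)-linear category, \(\mathcal C\) a split-closed pretriangulated DG category, and \(F\colon\mathcal B\to H^0\mathcal C\) a linear functor with \(\Hom^{<0}(Fx,Fy)=0\) for all \(x,y\). Then \(F\) extends uniquely to a functor \(\perf\mathcal B\to\mathcal C\).} Indeed, functors from \(\mathcal B\) factor through \(\tau_{\leq0}\mathcal C\), which is quasi-equivalent to \(H^0\mathcal C\) on the objects \(Fx\).

Thus an equivalence \(\perf A(f')\to\perf A(f)\) amounts to a tilting complex \(T\) with an isomorphism \(A(f')\cong\End(T)\). It is {\em \(Z\)-linear} if this isomorphism is, or equivalently if it induces the identity on \(HH^0=Z\). Such an equivalence extends along any flat map \(Z\to Z'\), compatibly with composition by the uniqueness above.

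\pg[Mapping classes.]\label{pg:mcg} Let \(\rho\) be the rotation with \(\rho L_j=L_{j+1}\). Let \(c_i\) be the segment of the zero section from \(z_{i-1}\) to \(z_i\), and let \(\psi_i\) be the half-twist along \(c_i\). We choose its direction so that \(\psi_iL_i\), starting at the end which carries the chords \(a_j\), follows \(L_{i+1}\), returns along \(L_i\), and then follows \(L_{i-1}\). The classes \(\psi_i\) and \(\rho\) generate \(\Mod\), and \(\rho\psi_i\rho^{-1}=\psi_{i+1}\).

A {\em full system} is a set of arcs \(\{\gamma L_0,\ldots,\gamma L_n\}\). Cutting along arcs gives three standard facts \cite{FM}.
\begin{itemize}
\item Every set of disjoint arcs lies in a full system.
\item The stabiliser of \(L_j\) is generated by the \(\psi_i\) with \(i\neq j\).
\item A class fixing every \(L_j\) is trivial, so the set \(\{L_j\}\) has stabiliser \(\langle\rho\rangle\cong\Z/N\).
\end{itemize}

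The next complex appears in \cite[Section 3]{EL}; it is a form of the mutation in \cite{IW}.

\pg[Proposition.]\label{prop:twist} {\em Let
\(L_i'=\big(L_{i-1}\oplus L_{i+1}\xrightarrow{(a_{i-1},\,-b_i)}L_i\big)\), in degrees \(0\) and \(1\). Then \(T=L_i'\oplus\bigoplus_{j\neq i}L_j\) is a tilting complex, and \(\End(T)\cong A(\psi_i^*f)\) as \(Z\)-algebras.}

\begin{proof}
Clearly \(T\) generates. Keep the arrows which do not touch \(i\), and replace the other four by the chain maps
\begin{equation}\label{eq:arrows}
a'_{i-1}=\begin{pmatrix}f_i\\a_ia_{i-1}\end{pmatrix},\quad b'_{i-1}=(1,0),\quad a'_i=(0,1),\quad b'_i=\begin{pmatrix}b_{i-1}b_i\\f_{i-1}\end{pmatrix}.
\end{equation}
Then \(b'_{i-1}a'_{i-1}=f_i\) and \(a'_ib'_i=f_{i-1}\). The maps \(f_i-a'_{i-1}b'_{i-1}\) and \(f_{i-1}-b'_ia'_i\) have null-homotopies \((0,-a_i)^t\) and \((b_{i-1},0)^t\). This defines a homomorphism \(A(\psi_i^*f)\to\End(T)\). Write \(p'_w\) for the image of \(p_w\). Since \(a'_ia'_{i-1}=a_ia_{i-1}\) and \(b'_{i-1}b'_i=b_{i-1}b_i\), we have \(p'_w=p_w\) when neither endpoint is \(i\).

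We compute one weight at a time, giving the differential of \(L'_i\) weight zero. For \(j\neq i\), only weights \(w\neq0\) occur in \(\Hom^\bullet(L_j,L'_i)\). The weight \(w\) part is \(Sp_{w-1}\oplus Sp_{w+1}\to Sp_w\), with matrix \((1,-f_i)\) if \(w>0\) and \((f_{i-1},-1)\) if \(w<0\). This map is surjective, and its kernel is free on \(p'_w\). For \(\Hom^\bullet(L'_i,L_j)\) we get the transposed matrices, in degrees \(-1\) and \(0\). They are split injective, with cokernel free on \(p'_w\).

Finally, each weight \(w\in N\Z\) of \(\Hom^\bullet(L'_i,L'_i)\) is a complex \(S^2\to S^5\to S^2\). By the two computations above with \(j=i\pm1\), the first map is split injective and the second is surjective. So the cohomology is an invertible \(S\)-module in degree zero. If \(w\geq0\), composition with \(a'_i\) maps it to \(Sp'_{w+1}\), and sends both \(p'_w\) and \(u^{w/N}\) to the generator. A surjection of invertible modules is bijective, so \(p'_w=u^{w/N}\) is a basis. For \(w<0\), use \(b'_{i-1}\) and \(v\).
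\end{proof}

\pg We obtain an equivalence \(\Phi_{\psi_i}\) which sends \(L_i\) to \(L'_i\) and fixes the other \(L_j\). Let \(\Phi_\rho\) increase all indices by one. Composing, we get \(\Phi_w\colon\perf A(w^*f)\to\perf A(f)\) for each word \(w\) in \(\psi_i^{\pm1},\rho^{\pm1}\). The formulae are universal, so by \ref{pg:extend} these functors commute with every base change \(S\to S'\), and with completion.

\pg[Lemma.]\label{lma:rigid} {\em Suppose that the \(f_i\) are non-zero-divisors and that \(Z'\) is flat over \(Z\). A \(Z'\)-linear autoequivalence of \(\perf(A\otimes_ZZ')\) which fixes each \(L_j\) is isomorphic to the identity.}

\begin{proof}
Put \(F=\prod f_i\) and \(M=e_jAe_0\). Since \(A[1/F]\) is a matrix algebra over \(Z[1/F]\), any \(Z\)-endomorphism of \(M\) is multiplication by some \(\sum_{r\geq0}\lambda_ru^r+\sum_{r>0}\lambda_{-r}v^r\) with \(\lambda_r\in S[1/F]\). Applying it to an \(a\)-path and to a \(b\)-path shows that all \(\lambda_r\) lie in \(S\). So \(\End_Z(M)=Z\), and this persists after flat base change.

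The autoequivalence comes from a \(Z'\)-automorphism \(\theta\) of \(A'=A\otimes_ZZ'\) fixing the \(e_j\). It acts on \(e_jA'e_0\) by a unit \(\mu_j\in Z'\). After conjugating by \(\sum\mu_je_j\), we may assume that \(\theta\) fixes \(A'e_0\) pointwise. This is a faithful left module, as one sees by inverting \(F\). Hence \(\theta=\id\).
\end{proof}

\pg[Lemma.]\label{lma:ideals} {\em In the local setting, let \(i<j<i+N\) and \(M=e_j\hA e_i\). Put \(g=f_i\cdots f_{j-1}\) and \(h=f_j\cdots f_{i+N-1}\). Then
\[gS=\{s\in S: sx\in(u,v)M\text{ for some }x\in M\setminus\n M\text{ with }ux\in\m M\}.\]
Exchanging \(u\) and \(v\) gives \(hS\).}

\begin{proof}
Let \(\alpha=p_{j-i}\) and \(\beta=p_{j-i-N}\), so that \(v\alpha=g\beta\) and \(u\beta=h\alpha\). The path basis gives
\[M/\m M=\kappa[\![u]\!]\alpha\oplus\kappa[\![v]\!]\beta,\qquad M/(u,v)M=(\hat S/h)\alpha\oplus(\hat S/g)\beta.\]
In any \(x\) as in the statement, the coefficient of \(\beta\) is a unit, so \(s\in g\hat S\cap S=gS\). Conversely, take \(x=\beta\).
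\end{proof}

\pg[Corollary.]\label{cor:compare} {\em For \(\lambda\in k^\times\), let \(\tau_\lambda\) multiply \(a_0\) by \(\lambda\) and \(b_0\) by \(\lambda^{-1}\). If a compactly supported mapping class \(g\) is a word \(w\) times twists about the ends, then the functor \(\Psi_g\) of \cite{EL} is \(\Phi_w\tau_{\lambda(g)}\), for a character \(\lambda\).}

\begin{proof}
It suffices to work over \(R\). By \cite[Section 3]{EL}, for a generator \(s\) the functors \(\Psi_s\) and \(\Phi_s\) agree on each \(L_j\), where \(\Phi_s=\id\) for a twist about an end. So they differ by an \(R\)-automorphism \(\theta\) of the algebra fixing the \(e_j\). On \(Z[1/F]=R[1/F][u^{\pm1}]\), the map \(\theta\) preserves or reverses weights. Hence \(\theta(u)\) is \(\lambda u\) or \(\lambda v\) with \(\lambda\in k^\times\). The second case is excluded by \ref{lma:ideals}, because \((t_0)\neq(t_1\cdots t_n)\) at the origin. By \ref{lma:rigid}, \(\theta\) induces \(\tau_\lambda\). By the same lemma, \(\tau_\lambda\Phi_s\tau_\lambda^{-1}\cong\Phi_s\), and the result follows.
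\end{proof}

\section{The central fibre}\label{sct:fibre}

\pg[Setup.] In the local setting, \(\Lambda=\hA\otimes_S\kappa\) is the completed path algebra over \(\kappa\) with relations \(a_ib_i=b_ia_i=0\). It is a completed gentle algebra, and it does not depend on \(f\).

Write \(\Sigma\setminus D=\HH/G\), with a complete hyperbolic metric of finite area, and represent arcs by geodesics. Let \(V=V_a\sqcup V_b\subset\partial\HH\) be the cusps over the two ends. The lifts of the \(L_i\) are the edges of a bipartite graph \(\TT\) with vertex set \(V\). This graph is a tree, because \(\Sigma\setminus D\) retracts onto the union of the truncated \(L_i\) and two horocycles. The orientation of \(\partial\HH\) gives a linear order \(<_p\) on the edges at each \(p\in V\). Passing to the next edge lifts an arrow \(a_i\) if \(p\in V_a\), and an arrow \(b_i\) if \(p\in V_b\).

Define a \(\kappa\)-linear category \(\tL\) whose objects are the edges. Its morphisms have a basis consisting of the identities and one morphism \(e\to e'\) whenever \(e<_pe'\). Morphisms at the same vertex compose as in an ordered set, and morphisms at different vertices compose to zero. Unique path lifting gives a functor \(\pi\colon\perf\tL\to\perf\Lambda\) with
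\begin{equation}\label{eq:cover}
\Hom^\bullet_\Lambda(\pi X,\pi Y)=\prod_{g\in G}\Hom^\bullet(X,gY).
\end{equation}

\pg[Strings and bands.]\label{pg:strings} A reduced edge path in \(\TT\), finite or infinite, defines a complex \(X\) over \(\tL\), unique up to shift. Its summands are the edges. Its differential consists of the basis morphisms between consecutive edges, which we call {\em letters}. We call \(X\) a {\em string}. The subgroup \(H\subset G\) preserving \(X\) with its grading is trivial or infinite cyclic. In the first case, \(\pi X\) is a {\em string complex}. In the second case, \(\pi X\otimes_{\kappa H}W\) is a {\em band complex}, for any finite-dimensional indecomposable \(\kappa H\)-module \(W\). These are the usual notions, since the homotopy words of \(\Lambda\) are the alternating sequences of \(a\)-paths and \(b\)-paths, each taken in either direction. We use the following theorem \cite[Theorems 1.1 and 1.2]{BT}; see also \cite{BD} and \cite[Theorem 2.7]{BDF}.

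{\em Over a completed or finite-dimensional gentle algebra, every complex of finitely generated projectives is homotopy equivalent to a direct sum of shifted string and band complexes, and these are indecomposable.}

A finite subtree of \(\TT\) spans a gentle algebra whose quiver is a tree. So the theorem also shows that the indecomposable objects of \(\perf\tL\) are the finite strings.

\pg[The curve of an object.]\label{pg:curve} Let \(E\in D^b(\operatorname{mod}\Lambda)\) be indecomposable, with string \(X\). We claim that \(X\) has two distinct endpoints in \(\partial\HH\).

Suppose that \(E\) is a string complex. Along an infinite tail of \(X\), the degrees tend to \(-\infty\). An edge receiving two letters contributes to cohomology, which is bounded, so the letters eventually all point inwards. If such a letter is a path of length at least two, its last arrow is a cocycle which is not a coboundary. So eventually the letters are alternately \(a_j\) and \(b_j\), for a fixed \(j\). The tail then follows the boundary of a component of \(\HH\setminus\TT\), and converges to a cusp over \(z_j\). Two tails cannot converge to the same cusp, as they would share edges.

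Suppose that \(E\) is a band complex. A parabolic element of \(G\) either fixes a vertex of \(\TT\), or translates along the boundary of a component of \(\HH\setminus\TT\) and changes degrees. So \(H\) is generated by a hyperbolic element, and \(X\) joins its fixed points. This element is primitive, since any root of it also preserves \(X\) and its grading.

Let \(c(E)\) be the image in \(\Sigma\setminus D\) of the geodesic joining the endpoints of \(X\).

Inverting \(u\) kills the \(b\)-paths, makes the \(a\)-paths invertible, and turns \(\Lambda\) into a matrix algebra over \(\kappa(\!(u)\!)\). Therefore \(E[u^{-1}]\) has one simple summand for each endpoint of \(X\) in \(V_a\), lying in the degree of the corresponding end edge. The same holds for \(v\) and \(V_b\).

\pg[Lemma.]\label{lma:cross} {\em Let \(X,Y\) be strings as in \ref{pg:curve}, with four distinct endpoints. Then \(\Hom^m(X,Y)\) is dual to \(\Hom^{1-m}(Y,X)\). The space \(\Hom^*(X,Y)\) is one-dimensional if the two pairs of endpoints are linked in \(\partial\HH\), and zero otherwise.}

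\begin{proof}
The strings have finitely many common vertices. Discarding distant edges changes neither the morphism complexes nor the linking, so assume that both strings are finite.

For \(p\in V\), let \(F_p\) be the functor on \(\tL\) sending the edges at \(p\) to \(\kappa\), the basis morphisms between them to \(1\), and the other edges to zero. There is a natural sequence
\[0\to\tL(e,e')\to\bigoplus_p\Hom(F_pe,F_pe')\to\tL(e',e)^\vee\to0.\]
The second map sends \((\phi_p)\) to \(y\mapsto\sum_p\pm\operatorname{tr}(F_p(y)\phi_p)\), with sign \(+\) on \(V_a\) and \(-\) on \(V_b\). The sequence is exact: its dimensions are \((1,2,1)\) if \(e=e'\), \((1,1,0)\) if \(e<_pe'\), and \((0,1,1)\) if \(e'<_pe\). Apply it to \(X\) and \(Y\). The complex \(F_pX\) is acyclic unless \(p\) is an endpoint of \(X\), and likewise for \(Y\). So the middle term is acyclic, and the connecting map gives the duality.

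A gentle algebra whose quiver is a tree is derived equivalent to a path algebra of type \(A\) \cite{AH}. Over the latter, \(\Hom^*\) between indecomposables has dimension at most one. Taking a finite subtree containing \(X\) and \(Y\), we get \(\dim\Hom^*(X,Y)\leq1\).

It remains to find the parity of \(\dim\Hom^\bullet(X,Y)\). This dimension is the number of pairs of edges \(e\in X\), \(e'\in Y\) with \(e=e'\) or \(e<_pe'\). Move all vertices of \(Y\) slightly along \(\partial\HH\) in the same direction. For one choice of direction, these are exactly the pairs of geodesics which now cross. The number of crossings between two paths in a disc is odd exactly when their endpoints are linked.
\end{proof}

\pg[Corollary.]\label{cor:cross} {\em Let \(E,E'\in D^b(\operatorname{mod}\Lambda)\) be indecomposable.
\begin{enumerate}[(a)]
\item If \(E\) is a band complex, then \(\Hom^0(E,E)\) and \(\Hom^1(E,E)\) have dimension at least \(\dim W\).
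\item If \(c(E)\) crosses \(c(E')\), then \(\Hom^m(E,E')\) and \(\Hom^{1-m}(E',E)\) contain nonzero classes for some \(m\). This includes self-crossings when \(E=E'\), and then the classes are not multiples of the identity.
\item Suppose that \(c(E)\) and \(c(E')\) are distinct and share no cusp, and that any band involved has \(\dim W=1\). Then \(\dim\Hom^*(E,E')\) is the number of crossings.
\end{enumerate}}

\begin{proof}
As in \eqref{eq:cover}, \(\Hom^\bullet(E,E')\) is a product of complexes \(C_g\) indexed by \(H\backslash G/H'\). If \(X\) and \(gX'\) have no common endpoint, then \(C_g=\Hom^\bullet(X,gX')\otimes\Hom_\kappa(W,W')\), where \(W=\kappa\) for a string complex. Crossings correspond to the double cosets for which the endpoints are linked. When \(E=E'\), the identity lies in \(C_1\). So (b) and (c) follow from \ref{lma:cross}.

For (a), the only basis morphisms between edges of \(X\) are identities and letters. Hence \(C_1\) is the cellular cochain complex of a circle with coefficients in the local system \(\End_\kappa(W)\). Both of its cohomology groups have the dimension of the centraliser of the monodromy, which is at least \(\dim W\).
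\end{proof}

\pg[Proposition.]\label{prop:equiv} {\em For an arc \(\ell\), let \(X_\ell\) be the finite string complex with curve \(\ell\) for which \(X_\ell[u^{-1}]\) lies in degree zero. Then \(\Phi_wX_\ell\cong X_{w\ell}\) over \(\Lambda\), for every word \(w\).}

\begin{proof}
This is clear for \(\rho\), so it suffices to treat \(\Phi=\Phi_{\psi_i}\). Lift \(\psi_i\) to a homeomorphism \(\tilde\psi\) of \(\HH\cup\partial\HH\). For an edge \(e\), let \(Y_e\) be the string joining the endpoints of \(\tilde\psi e\), with its end edges in degree zero. By \ref{pg:mcg}, \(\pi Y_e\cong\Phi\pi e\).

Let \(p\in V_a\), and let \(e_-,e_\circ,e_+\) denote consecutive edges at \(\tilde\psi p\) over \(L_{i-1},L_i,L_{i+1}\). As \(e\) runs in order through the edges at \(p\), the \(Y_e\) run in order through the edges at \(\tilde\psi p\), except that each \(e_\circ\) is replaced by a three-edge string \(Y\) beginning with \(e_+\). When \(f=0\), the maps \(a'_{i-1}\) and \(a'_i\) of \eqref{eq:arrows} lift to the maps \(e_-\to Y\) and \(Y\to e_+\) given by \(e_-\to e_+\) and \(\id_{e_+}\). The situation at \(V_b\) is symmetric.

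So \(\Phi\pi\) lifts on objects and on arrows. By \eqref{eq:cover}, the lifts satisfy the relations of \(\tL\), and there are no negative morphisms between the \(Y_e\). By \ref{pg:extend}, we get an endofunctor \(\tilde\Phi\) of \(\perf\tL\) with \(\tilde\Phi e=Y_e\) and \(\pi\tilde\Phi\cong\Phi\pi\).

Write \(X_\ell=\pi X\). Since \(\pi\tilde\Phi X\cong\Phi X_\ell\) is indecomposable, \(\tilde\Phi X\) is a finite string. The homomorphism \(K_0(\perf\tL)\to\mathbb F_2[V]\) sending an edge to the sum of its vertices sends each string to the sum of its endpoints. It intertwines \(\tilde\Phi\) with \(\tilde\psi\), because it does so on edges. Thus \(\Phi X_\ell\) is a shift of \(X_{\psi_i\ell}\). The shift is zero, since \(L'_i[u^{-1}]\) has cohomology only in degree zero, so that \(\Phi\) becomes a Morita equivalence on inverting \(u\).
\end{proof}

\pg[Corollary.]\label{cor:action} {\em For every \(S\), the functor \(\Phi_w\) depends only on the class of \(w\) in \(\Mod\).}

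\begin{proof}
By base change, it suffices to show that \(\Phi_w\cong\id\) over \(R\) when \(w\) is trivial in \(\Mod\). Give the arrows degree \(1\) and the \(t_i\) degree \(2\). The complex \(L'_i\) can be graded so that the maps \eqref{eq:arrows} have degree \(1\), so our equivalences lift to graded modules. Hence \(\Phi_wL_j\) is represented by a minimal complex of graded projectives. Its reduction to \(\Lambda\) at the origin is still minimal, and is isomorphic to \(L_j\) by \ref{prop:equiv}. So \(\Phi_wL_j\cong L_j\), and \ref{lma:rigid} applies.
\end{proof}

\pg\label{pg:arcs} Together with \ref{cor:compare}, this proves the opening assertions of \ref{thm:main}. For an arc \(\ell=\gamma L_j\), put \(L_\ell=\Phi_\gamma L_j\in\perf A\). This is well defined by the description of stabilisers in \ref{pg:mcg}. In the local setting, \(L_\ell\) reduces to \(X_\ell\). The complex \(X_\ell\) is minimal, so \(L_\ell\cong L_j[m]\) over \(\hA\) forces \(\ell=L_j\) and \(m=0\). Applying the \(\Phi_\gamma\), we see that the objects \(L_\ell[m]\) are pairwise non-isomorphic.

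\pg[Proof of \ref{thm:main}(C).]\label{pf:C} Disjoint arcs lie in a full system, so they give summands of a tilting complex.

For the converse, write \(\bar T=T\otimes_S\kappa\). For bounded complexes \(T,T'\) of finitely generated projective \(\hA\)-modules, \(C=\Hom^\bullet(T,T')\) is a bounded complex of finite \(\hZ\)-modules which are flat over \(S\), and \(\bar C=\Hom^\bullet(\bar T,\bar T')\). Top cohomology commutes with reduction. By Nakayama's lemma, \(H^{>0}(C)=0\) if and only if \(H^{>0}(\bar C)=0\), and in that case \(H^0(C)\to H^0(\bar C)\) is surjective.

Now suppose that \(\Hom^{>0}(T,T)=0\), so that the same holds for \(\bar T\). By \ref{cor:cross}(a), \(\bar T\) is a sum of finite string complexes. The object \(\bar T[u^{-1}]\) has no positive self-extensions over a simple algebra, so it lies in a single degree. The same holds for \(\bar T[v^{-1}]\). A string with both endpoints in \(V_a\), or both in \(V_b\), has an odd number of letters, so its end edges lie in different degrees. By \ref{pg:curve}, such strings do not occur.

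Thus the curve of each summand joins the two ends of \(\Sigma\). By \ref{cor:cross}(b), these curves are simple and do not cross each other, since one of \(m\) and \(1-m\) is positive. So \(\bar T\cong\bar T'\), where \(T'\) is a single shift of a sum of disjoint arcs. By the previous discussion, this isomorphism lifts to a map \(T\to T'\). Its cone has zero reduction, and hence is zero. Finally, a silting complex generates \(K_0(\perf\hA)=\Z^N\), so it involves all the arcs of a full system.\qed

\section{Autoequivalences}

\pg[Lemma.]\label{lma:glue} {\em Call a \(Z\)-linear autoequivalence \(\Phi\) {\em trivial at} a prime of \(Z\) if its completion there is a shift. If \(\Phi\) is trivial at all maximal ideals, then \(\Phi\cong-\otimes_Z\NN[m]\) for a line bundle \(\NN\) and a locally constant \(m\). If \(\Phi\) is trivial at a prime, it is trivial at all smaller primes.}

\begin{proof}
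The cohomology modules of \(\Phi(A)\) are projective, and exactly one is nonzero at each maximal ideal. So on each connected component of \(\Spec Z\), we have \(\Phi(A)=M[m]\) for a \(Z\)-central bimodule \(M\). Put \(\NN=\{x\in M:ax=xa\text{ for all }a\in A\}\). Its formation commutes with flat base change. Hence \(\NN\) is invertible and \(A\otimes_Z\NN\to M\) is bijective, since both statements hold in every completion. For the last assertion, apply this argument over the local ring of the given prime.
\end{proof}

\pg[Proof of \ref{thm:main}(A).]\label{pf:A} Suppose that some maximal ideal contains all the \(f_i\), and localise there. If \(\Phi_\gamma\cong\id\), then \(\gamma\) fixes every \(L_j\) by \ref{pg:arcs}, so \(\gamma=1\).

Suppose instead that \((f_0,\ldots,f_n)=S\). Let \(B\subset\PMod\) consist of the classes which become trivial when any one point of \(D\) is forgotten. Take \(\gamma\in B\), fix \(j\), and work over \(R[t_j^{-1}]\). There is an isotopy from \(L_i\) to \(\gamma L_i\) which crosses \(z_j\) finitely often and avoids the other marked points. The arcs before and after a crossing are neighbours in a full system, separated by \(z_j\). The arrows between their objects compose to \(t_j\), so they are isomorphisms. Thus \(\Phi_\gamma\) fixes each \(L_i\), and \(\Phi_\gamma\cong\id\) by \ref{lma:rigid}. By base change, the same holds over \(S[f_j^{-1}]\). These open sets cover \(\Spec S\), so \(B\) acts through the abelian group \(\Pic(Z)\) by \ref{lma:glue}.

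By the Birman exact sequence, \(B\) is a normal subgroup of \(\pi_1(\Sigma\setminus\{z_1,\ldots,z_n\},z_0)\), which is free of rank \(N\geq2\). It contains the iterated commutator \([x_1,[x_2,\ldots,x_n]]\) of the generators encircling \(z_1,\ldots,z_n\) (meaning \(x_1\) if \(n=1\)). A nontrivial normal subgroup of a nonabelian free group is nonabelian, so the action is not faithful.\qed

\pg[Proof of \ref{thm:main}(B).]\label{pf:B1} Let \(S\) be centred at \(\m\). Then \(\Spec S\), and hence \(\Spec Z\), is connected. Each \(S/(f_i)\) embeds in its localisation at \(\m\), so \(\Mod_f\) is the same for \(S\) and for \(S_\m\).

For \(\gamma\in\Mod_f\), we have \((\gamma^*f)_i=\epsilon_if_i\) for units \(\epsilon_i\) with product \(1\). Rescaling \(b_i\) by \(\epsilon_i^{-1}\) gives a \(Z\)-algebra isomorphism \(\iota_\gamma\colon A(f)\to A(\gamma^*f)\). Such rescalings preserve the objects \(L_j\) and \(L'_i\). By \ref{lma:rigid} they commute with the half-twist functors and with \(\Phi_\rho\), so they preserve all the \(L_\ell\).

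Hence the autoequivalence \(\Theta_\gamma=\Phi_\gamma\iota_\gamma\) sends \(L_\ell\) to \(L_{\gamma\ell}\), and \(\gamma\mapsto\Theta_\gamma\) is a homomorphism by \ref{lma:rigid}. Shifts and line bundles commute with \(Z\)-linear equivalences, so we obtain a homomorphism
\[\Mod_f\times\Pic(Z)\times\Z\to\Auteq_Z(\perf A).\]
If \((\gamma,\NN,m)\) is in the kernel, then completing at \(\n=(\m,u,v)\) and using \ref{pg:arcs} gives \(\gamma=1\) and \(m=0\). The line bundle is recovered from its bimodule as in \ref{lma:glue}, so it is trivial. This proves injectivity, both for \(A\) and for \(\hA\).

\pg\label{pf:B2} Next let \(\Phi\) be a \(\hZ\)-linear autoequivalence of \(\perf\hA\). By (C), there are \(\gamma\) and \(m\) such that \(\Phi_\gamma^{-1}\Phi[-m]\) permutes the \(L_j\). This functor comes from a \(\hZ\)-algebra isomorphism \(\hA(f)\to\hA(\gamma^*f)\) with \(e_j\mapsto e_{\nu(j)}\). By \ref{lma:ideals}, the \(\hZ\)-modules \(e_j\hA e_i\), for \(j=i+1,\ldots,i+n\), determine the strictly decreasing ideals
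\[(f_i)\supsetneq(f_if_{i+1})\supsetneq\cdots\]
of \(S_\m\). Comparing the largest of these on the two sides gives \(\nu(i+1)=\nu(i)+1\) and \((f_i)=((\gamma^*f)_{\nu(i)})\). Multiplying \(\gamma\) by a power of \(\rho\), we may assume that \(\nu=\id\). Then \(\gamma\in\Mod_f\), and \(\Phi\cong\Theta_\gamma[m]\) by \ref{lma:rigid}. This proves the statement about \(\hA\).

\pg\label{pf:B3} Finally let \(\Phi\) be a \(Z\)-linear autoequivalence of \(\perf A\). By \ref{pf:B2}, we may compose it with some \(\Theta_\gamma\) to make it trivial at \(\n\). By \ref{lma:glue}, it suffices to show that it is then trivial at every maximal ideal \(\mathfrak P\).

This is automatic when \(A_{\mathfrak P}\) is Morita equivalent to \(Z_{\mathfrak P}\). Indeed, over a commutative local ring, a minimal complex with two nonzero terms has a positive self-extension, given by a map from its first term to its last. This deals with the case where \(u\) or \(v\) is not in \(\mathfrak P\).

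Otherwise \(\mathfrak P=(\p,u,v)\), and \(I=\{i:f_i\in\p\}\) is nonempty. Over \(S_\p\), the arrows \(a_j,b_j\) with \(j\notin I\) are invertible. So \(A\) is Morita equivalent to \(eAe\), where \(e=\sum_{i\in I}e_i\). This is the algebra \(A(f')\) on \(|I|\) vertices, where \(f'_i=f_i\cdots f_{i'-1}\) and \(i'\) is the successor of \(i\) in \(I\). Each \(f'_i\) is a unit multiple of \(f_i\). If \(|I|=1\), we are in the previous case. If not, \ref{pf:B2} for \(S_\p\) and \(f'\) gives a class \(\gamma'\) such that \(\Theta_{\gamma'}^{-1}\Phi\) is trivial at \(\mathfrak P\).

Choose a minimal prime \(\q\subset\p\) of the ideal \((f_i:i\in I)\). Since \(S\) is centred, \((\q,u,v)\) lies in both \(\mathfrak P\) and \(\n\). So \(\Phi\) and \(\Theta_{\gamma'}^{-1}\Phi\) are both trivial at \((\q,u,v)\), and hence so is \(\Theta_{\gamma'}\). All the \(f'_i\) lie in \(\q\), so \ref{pg:arcs} for \(S_\q\) gives \(\gamma'=1\). Thus \(\Phi\) is trivial at \(\mathfrak P\).\qed

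\section{Spherical objects}\label{sct:bricks}

\pg[Setup.] From now on we are in the local setting, with \(\kappa\) algebraically closed. The \(\Phi_\gamma\) extend to unbounded derived categories. They preserve \(\DD\), which consists of the objects \(E\) such that \(\Hom^*(P,E)\) has finite length for all perfect \(P\).

It will help to compare with one particular deformation of \(\Lambda\). Let \(\Pi\) be the algebra \(\hA\) for \(S=\kappa[\![t]\!]\) and \(f_i=t\). This is the completed preprojective algebra of type \(\tilde A_n\). It has global dimension \(2\), and its finite length derived category is \(2\)-Calabi--Yau, with Euler form given by the affine Cartan matrix:
\[\chi(x,y)=\partial x\cdot\partial y,\qquad\text{where }\partial\colon K_0(\DD)=\Z^N\to\Z^D,\quad\partial[\kappa_j]=z_j-z_{j-1}.\]
The kernel of \(\partial\) is spanned by \(\delta=\sum[\kappa_j]\). A {\em root} is a nonzero \(x\) with \(\chi(x,x)\leq2\). It is {\em real} if \(\partial x=z_p-z_q\) with \(p\neq q\), and otherwise it is a multiple of \(\delta\). The functor \(\Phi_{\psi_i}\) acts on classes by the reflection \(x_i\mapsto x_{i-1}+x_{i+1}-x_i\). So each \(\Phi_\gamma\) fixes \(\delta\) and permutes the roots.

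\pg[Lemma.]\label{lma:descent} {\em (a) For complexes \(E,F\) of \(\Lambda\)-modules with finite length total cohomology, the lowest nonzero group \(\Hom^m(E,F)\), and its degree, are the same over \(\Lambda\), \(\hA\) and \(\Pi\). If there is no such group over one of these rings, there is none over the others.

(b) Every brick in \(\DD\) is the restriction of a brick over \(\Lambda\), and its class is a root.}

\begin{proof}
(a) We have \(\Hom^*_{\hA}(E,F)=\Hom^*_\Lambda(E\otimes^L_{\hA}\Lambda,F)\). By flatness, the bimodule complex \(\Lambda\otimes^L_{\hA}\Lambda\) has cohomology \(\Lambda\otimes_\kappa\Tor^S_r(\kappa,\kappa)\) in degree \(-r\). So the fibre of \(E\otimes^L_{\hA}\Lambda\to E\) has a Postnikov tower whose layers are sums of copies of \(E[r]\) with \(r\geq1\). By boundedness, only finitely many layers affect each \(\Hom^m\). If \(\Hom^m_\Lambda(E,F)=0\) for \(m<m_0\), it follows that \(\Hom^m_\Lambda(E,F)=\Hom^m_{\hA}(E,F)\) for \(m\leq m_0\). The ring \(\Pi\) is a special case of \(\hA\).

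(b) Let \(P\) be a projective resolution of the brick \(E\). The DG \(S\)-algebra \(\mathcal E=\tau_{\leq0}\Hom^\bullet(P,P)\) maps quasi-isomorphically onto \(\kappa\). Since \(\hA\) is flat over \(S\), the map \(\mathcal E^{op}\otimes_S\hA\to\Lambda\) is a quasi-isomorphism, and it is compatible with the maps from \(\hA\). As \(P\) is a DG module over its source, \(E\) is restricted from \(\Lambda\). By (a), the resulting object is a brick over \(\Lambda\) and over \(\Pi\). Hence \(\chi([E],[E])=2-\dim\Hom^1_\Pi(E,E)\leq2\). We will see in \ref{pf:D} that \([E]\neq0\); that argument uses only this inequality.
\end{proof}

\pg\label{pg:brickcurve} Regard a brick \(E\) as an object over \(\Lambda\), and put \(c=c(E)\). If \(E\) is a band complex, then \(\dim W=1\) by \ref{cor:cross}(a). The curve \(c\) is simple by \ref{cor:cross}(b), since one of \(m\) and \(1-m\) is at most zero. It does not run into the ends of \(\Sigma\), because \(E[u^{-1}]=E[v^{-1}]=0\). So its closure \(\bar c\subset\Sigma\) is either a matching path, or a simple closed curve through at most one point of \(D\). By adjunction and \ref{cor:cross}(c),
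\begin{equation}\label{eq:count}
\operatorname{length}H^*(\Phi_\gamma^{-1}E)e_j=\dim\Hom^*_\Lambda(X_{\gamma L_j},E)=\#(\gamma L_j\cap c).
\end{equation}
Since geodesics are in minimal position, the right side is a geometric intersection number.

In particular, the curve of \(\Phi_\gamma\kappa_j\) meets \(\gamma L_j\) once and misses the rest of the full system. A closed curve meets all arcs with the same parity, so this curve is a matching path. Each half of it lies in a strip with one marked point, so it is \(\gamma c_j\).

\pg[Proof of \ref{thm:main}(D).]\label{pf:D} Suppose that \(\bar c\) is a matching path. Then \(\bar c=\gamma c_0\) for some \(\gamma\), and \eqref{eq:count} shows that \(\Phi_\gamma^{-1}E\) is a shift of \(\kappa_0\). Together with \ref{pg:brickcurve}, this gives the bijection.

Suppose that \(\bar c\) is closed. For any \(\gamma\), the coordinates of the class of \(E'=\Phi_\gamma^{-1}E\) all have the same parity, by \eqref{eq:count}. So \(\partial[E']\) has even entries and square at most \(2\). It is therefore zero, and \([E']\in\Z\delta\).

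If \(\bar c\) separates the ends of \(\Sigma\), choose \(\gamma\) so that each \(\gamma L_j\) meets it once. Then each \(\kappa_j\) occurs exactly once in \(H^*(E')\). Since \([E']\in\Z\delta\), they occur in degrees of one parity. Over \(\Pi\), such a complex is the sum of its cohomology modules, because \(\Ext^{\geq3}_\Pi=0\). But \(E'\) gives a brick over \(\Pi\), so it lies in a single degree. It is thus a shifted module of dimension vector \((1,\ldots,1)\).

It remains to exclude the case where \(\bar c\) bounds a disc in \(\Sigma\). Let \(r\) be the number of marked points in the closed disc. Choose \(\gamma\) so that \(\gamma^{-1}\) takes this disc to a thin disc containing \(c_1\cup\cdots\cup c_{r-1}\), with \(z_1,\ldots,z_{r-1}\) in its interior. By \eqref{eq:count}, the composition factors of \(H^*(E')\) are among \(\kappa_1,\ldots,\kappa_{r-1}\). In particular \(\kappa_0\) does not occur, so \([E']=0\).

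For \(2\leq j\leq r-1\), the path \(\gamma c_j\) is disjoint from \(\bar c\). By \ref{cor:cross}(c) and \ref{lma:descent}(a), both \(\Hom^*(E',\kappa_j)\) and \(\Hom^*(\kappa_j,E')\) vanish. So the top cohomology \(H^t(E')\) surjects onto \(\kappa_1\), and the bottom cohomology \(H^b(E')\) contains \(\kappa_1\). Hence
\[\Hom^{b-t}(E',E')=\Hom(H^t(E'),H^b(E'))\neq0.\]
Since \(E'\) is a brick, \(b=t\). This contradicts \([E']=0\).\qed

\pg[Corollary.]\label{cor:spherical} {\em Up to shift, the bricks with \(\Hom^1(E,E)=0\) correspond to the matching paths whose endpoints \(z_p,z_q\) satisfy \((f_p,f_q)=\m\). For a smooth threefold, these are exactly the spherical objects of \(\DD\).}

\begin{proof}
Self-extensions of \(\kappa_j\) are modules over \(\hA/(1-e_j)=\hat S/(f_{j-1},f_j)\). They all split exactly when this ring is \(\kappa\). Now apply \(\Phi_\gamma\).

In a module of dimension vector \((1,\ldots,1)\), at most one of \(a_j,b_j\) acts nontrivially for each \(j\). If both vanish for some \(j\), deform \(a_j\) to first order. Otherwise, rescale one nonzero arrow to first order, which changes the monodromy around the quiver. Either way we get a non-split self-extension. The last assertion follows from \(3\)-Calabi--Yau duality.
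\end{proof}

\section{Stability conditions}\label{sct:stab}

\pg Let \(\heart_\gamma\subset\DD\) be the image under \(\Phi_\gamma\) of the category of finite length modules. The heart \(\heart_\gamma[m]\) determines \(m\) and the full system \(\{\gamma L_j\}\). To see this, note that a perfect complex whose morphisms to all simple modules lie in degree zero is projective, and use \ref{pg:arcs}.

\pg[Proposition.]\label{prop:hearts} {\em Every finite length heart of a bounded t-structure on \(\DD\) is of the form \(\heart_\gamma[m]\).}

\begin{proof}
The simple objects \(E_0,\ldots,E_n\) of the heart are bricks whose classes form a basis of \(K_0(\DD)\). For \(i\neq j\) we have \(\Hom^{\leq0}(E_i,E_j)=0\). By \ref{lma:descent}, this also holds over \(\Lambda\) and over \(\Pi\). By duality, \(\Hom^*_\Pi(E_i,E_j)\) lies in degree one. So \(\chi([E_i],[E_j])\leq0\), and equality implies that \(E_i\) and \(E_j\) are completely orthogonal in \(\DD\).

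The category \(\DD\) has no orthogonal decomposition, since \(\Ext^1(\kappa_j,\kappa_{j\pm1})\neq0\). Hence no \([E_i]\) is a multiple of \(\delta\). So each \(E_i\) corresponds to a matching path, which we orient using \(\partial[E_i]\). These paths are distinct, and they do not cross, by \ref{cor:cross}(b).

Since \(\partial[E_i]\cdot\partial[E_j]\leq0\), no two paths start at the same point, and no two end at the same point. There are \(N\) paths and \(N\) points, so the paths form disjoint cycles covering \(D\). There is only one cycle, because \(\partial\) has rank \(N-1\). As \(\sum[E_i]\) is nonzero modulo \(2\), this cycle meets some \(L_j\) an odd number of times, so it separates the ends. It is therefore the image of the zero section under some \(\gamma\).

After renumbering, \(E_j=\Phi_\gamma\kappa_j[m_j]\). Now \(\Ext^1(\kappa_j,\kappa_{j\pm1})\neq0\) and \(\Hom^{\leq0}(E_j,E_{j\pm1})=0\) give \(m_j\geq m_{j\pm1}\). So all the \(m_j\) are equal.
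\end{proof}

We now prove \ref{thm:main}(E), following the strategy of Bridgeland \cite{Br3}. The preceding proposition is what lets us treat every component.

\pg\label{pg:gap} The central charge \(\zeta\) defines a local homeomorphism \(\Stab(\DD)\to\Hom(K_0(\DD),\C)\) \cite{Br1}. Stable objects are bricks, so their classes are roots. The roots lie in finitely many cosets of \(\Z\delta\).

Suppose that no root has real charge. Then \(|\operatorname{Im}\zeta|\) has a positive lower bound on the roots, and hence on the nonzero objects of the heart. So the heart has finite length, and it is some \(\heart_\gamma[m]\).

\pg[Lemma.] {\em \(\Stab(\DD)\) is a covering space of \(U=\{\zeta:\zeta(x)\neq0\text{ for all roots }x\}\).}

\begin{proof}
First take a stability condition for which non-proportional roots have \(\mathbb R\)-linearly independent charges, and let \(\alpha\) be a real root. The rays of the roots accumulate only at \(\pm\zeta(\delta)\). So we can rotate until no root has real charge and \(\alpha\) has the largest phase among roots in the upper half-plane. By \ref{pg:gap}, the classes of the simple objects of the heart form a base of the root system, and \(\alpha\) is a non-negative combination of them. By maximality of its phase, \(\alpha\) is one of them. Thus every real root is the class of a stable object.

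Such stability conditions are dense, and the constant in the support property is locally uniform on \(\Stab(\DD)\). So every stability condition satisfies \(|\zeta(\alpha)|\geq\varepsilon\|\alpha\|\) for some \(\varepsilon>0\) and all real roots \(\alpha\). Applying this to \(\alpha+r\delta\) with \(r\to\infty\) gives \(\zeta(\delta)\neq0\). Hence \(\zeta\in U\).

The unit vectors \(x/\|x\|\), for \(x\) a root, form a compact set. So all stability conditions over a small ball in \(U\) satisfy the support property with one constant. The deformation theorem \cite[Theorem 7.1]{Br1} lifts a ball of charges around each of them, of radius depending only on this constant. Thus sufficiently small balls are evenly covered.
\end{proof}

\pg\label{pg:walls} Let \(U_1\subset U\) be the locus where \(\zeta(\delta)=\sqrt{-1}\), and let \(\Stab_1\) be its preimage. Along a generic path in \(\Stab_1\), the heart is some \(\heart_\gamma[m]\), and it changes only at the finitely many times when the charge of a single simple object \(\Phi_\gamma\kappa_j[m]\) crosses the real axis. It then changes by one of the two tilts at that object, according to the half-axis which is crossed \cite[Lemma 5.5]{Br2}.

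These tilts are \(\heart_{\gamma\psi_j}[m]\) and \(\heart_{\gamma\psi_j^{-1}}[m]\). Indeed, the definition of \(L'_j\) shows that \(\heart_{\psi_j}\) consists of the complexes with cohomology in degrees \(0\) and \(1\) such that \(H^1\) is supported at \(j\) and \(H^0\) has no submodule \(\kappa_j\). This is one tilt at \(\kappa_j\), and the other is its inverse.

So \(m\) is constant on each component of \(\Stab_1\). It is even, because \(\operatorname{Im}\zeta(\delta)>0\). The charges compatible with a given heart form a convex set, both tilts at each simple object can be realised by paths, and the \(\psi_j\) act transitively on full systems. Hence \(\Stab_1\) has exactly one component for each even \(m\).

\pg It remains to identify these components. Given \(\zeta\in U_1\), choose points \(w_j\) on the flat cylinder \(\C/\sqrt{-1}\,\Z\) with \(w_j-w_{j-1}=\zeta(\kappa_j)\). The charges of the real roots are all the lifts to \(\C\) of the differences \(w_p-w_q\) with \(p\neq q\). So the points are distinct, and we obtain a covering map from \(U_1\) to the space \(\mathcal M_{0,n+3}\) of such configurations modulo translation. The fundamental group of \(\mathcal M_{0,n+3}\) is \(\PMod\).

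No root has real charge exactly when the \(w_j\) have distinct heights. The horizontal lines separating them then form a full system, whose arcs correspond to the simple objects of the heart. When two points exchange heights, this system changes by a half-twist of the arc between them. The sign of the half-twist is determined by the sign of the real part of their difference. For one of the two orientations of the flat cylinder, this is exactly the rule in \ref{pg:walls}. So the full system of the heart follows the horizontal full system along any generic path.

A loop in \(\Stab_1\) therefore has monodromy in \(\PMod\) which fixes a full system. By \ref{pg:mcg}, this monodromy is trivial. So each component of \(\Stab_1\) is the universal cover of \(\mathcal M_{0,n+3}\), which is Teichm\"uller space. Finally, the action of \(\C\) gives \(\Stab(\DD)=(\C\times\Stab_1)/2\Z\), where \(2\Z\) acts on \(\Stab_1\) by even shifts and permutes its components simply transitively. This proves \ref{thm:main}(E).\qed

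\begin{thebibliography}{99}\small
\bibitem{APS} C.~Amiot, P.-G.~Plamondon and S.~Schroll, A complete derived invariant for gentle algebras via winding numbers and Arf invariants, {\em Selecta Math.} 29 (2023).
\bibitem{AH} I.~Assem and D.~Happel, Generalized tilted algebras of type \(A_n\), {\em Comm. Algebra} 9 (1981).
\bibitem{BDF} V.~Bekkert, Yu.~Drozd and V.~Futorny, Derived tame local and two-point algebras, {\em J. Algebra} 322 (2009).
\bibitem{BT} R.~Bennett-Tennenhaus, Functorial filtrations for homotopy categories of some generalisations of gentle algebras, arXiv:1608.08514.
\bibitem{Br1} T.~Bridgeland, Stability conditions on triangulated categories, {\em Ann. of Math.} 166 (2007).
\bibitem{Br2} T.~Bridgeland, Stability conditions on a non-compact Calabi--Yau threefold, {\em Comm. Math. Phys.} 266 (2006).
\bibitem{Br3} T.~Bridgeland, Stability conditions and Kleinian singularities, {\em IMRN} (2009).
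\bibitem{BD} I.~Burban and Yu.~Drozd, Derived categories of nodal algebras, {\em J. Algebra} 272 (2004).
\bibitem{DS} W.~Donovan and E.~Segal, Mixed braid group actions from deformations of surface singularities, {\em Comm. Math. Phys.} 335 (2015).
\bibitem{Eisele} F.~Eisele, Bijections of silting complexes and derived Picard groups, arXiv:2101.06258.
\bibitem{EL} J.~Evans and Y.~Lekili, Noncommutative crepant resolutions of \(cA_n\) singularities via Fukaya categories, arXiv:2307.06592.
\bibitem{FM} B.~Farb and D.~Margalit, {\em A primer on mapping class groups}, Princeton, 2012.
\bibitem{GTW} A.~Gadbled, A.-L.~Thiel and E.~Wagner, Categorical action of the extended braid group of affine type \(A\), {\em Commun. Contemp. Math.} 19 (2017).
\bibitem{HKK} F.~Haiden, L.~Katzarkov and M.~Kontsevich, Flat surfaces and stability structures, {\em Publ. Math. IH\'ES} 126 (2017).
\bibitem{HaW1} W.~Hara and M.~Wemyss, Spherical objects in dimensions two and three, arXiv:2205.11552.
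\bibitem{HaW2} W.~Hara and M.~Wemyss, Spherical and semibrick classifications, arXiv:2509.02009.
\bibitem{HiW1} Y.~Hirano and M.~Wemyss, Faithful actions from hyperplane arrangements, {\em Geom. Topol.} 22 (2018).
\bibitem{HiW2} Y.~Hirano and M.~Wemyss, Stability conditions for 3-fold flops, {\em Duke Math. J.} 172 (2023).
\bibitem{IUU} A.~Ishii, K.~Ueda and H.~Uehara, Stability conditions on \(A_n\)-singularities, {\em J. Differential Geom.} 84 (2010).
\bibitem{IU} A.~Ishii and H.~Uehara, Autoequivalences of derived categories on the minimal resolutions of \(A_n\)-singularities on surfaces, {\em J. Differential Geom.} 71 (2005).
\bibitem{IW} O.~Iyama and M.~Wemyss, Reduction of triangulated categories and maximal modification algebras for \(cA_n\) singularities, {\em J. Reine Angew. Math.} 738 (2018).
\bibitem{KS} A.~Keating and I.~Smith, Symplectomorphisms and spherical objects in the conifold smoothing, arXiv:2301.10525.
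\bibitem{Keller} B.~Keller, Bimodule complexes via strong homotopy actions, {\em Algebr. Represent. Theory} 3 (2000).
\bibitem{KhS} M.~Khovanov and P.~Seidel, Quivers, Floer cohomology, and braid group actions, {\em J. Amer. Math. Soc.} 15 (2002).
\bibitem{KM} Y.~Kimura and Y.~Mizuno, Two-term tilting complexes for preprojective algebras of non-Dynkin type, arXiv:1908.02424.
\bibitem{Mamaev} D.~Mamaev, Fukaya categories of surfaces with DG coefficients, arXiv:2610.36119.
\bibitem{Opper1} S.~Opper, Spherical objects, transitivity and auto-equivalences of Kodaira cycles via gentle algebras, arXiv:2011.08288.
\bibitem{Opper2} S.~Opper, Autoequivalences of Fukaya categories of surfaces and graded gentle algebras, arXiv:2510.11543.
\bibitem{OPS} S.~Opper, P.-G.~Plamondon and S.~Schroll, A geometric model for the derived category of gentle algebras, arXiv:1801.09659.
\bibitem{Rickard} J.~Rickard, Lifting theorems for tilting complexes, {\em J. Algebra} 142 (1991).
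\bibitem{Toda} Y.~Toda, Stability conditions and Calabi--Yau fibrations, arXiv:math/0608495.
\bibitem{XL} B.~Xie and Y.~Li, Plumbings of lens spaces and crepant resolutions of compound \(A_n\) singularities, arXiv:2511.22837.
\end{thebibliography}

\end{document}
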